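# Rigorous theory of magnetic short-range order in the doped Hubbard model at strong coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetic short-range order (SRO) of the hole-doped $t$–$t'$-Hubbard model on the square lattice ($t'\le0$) is studied in the thermodynamic limit for large $U/t$ and small doping $\delta$, without a saddle-point or cluster approximation. We prove that the holes live in ferromagnetic domains and obey an exclusion principle there, with at least the fraction $\theta=2(3/5)^{3/2}=0.9295\ldots$ of the free-fermion kinetic energy. It follows that antiferromagnetic SRO ends at a doping of order $\sqrt{t/U}$. For $t'=0$ the nearest-neighbour spin correlation is negative for $\delta\le0.31\sqrt{t/U}$ and positive for $\delta\ge0.73\sqrt{t/U}$. At $U=\infty$ and small positive $\delta$, more than 92% of the lattice is ferromagnetic on all scales well below the distance between holes. The finite-field spin susceptibility is shown to increase upon doping.

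**PACS numbers:** 71.10.Fd, 75.10.-b, 75.10.Lp

## 1 Introduction

In a doped Mott insulator, superexchange favours antiparallel spins, whereas a hole moves most easily through parallel ones. Two questions arise: (i) up to which doping does antiferromagnetic SRO survive, and (ii) what replaces it?

Trapper, Ihle and Fehske [1] treated these questions by a slave-boson saddle point combined with the cluster variational method. For $U/t\le10$ they found antiferromagnetic SRO in a wide doping region, with a spin susceptibility that grows upon doping. The error of this approach is not controlled. Much numerical information has since been obtained at such couplings [2].

For large $U/t$, variational arguments suggest a separation into an undoped antiferromagnet and a hole-rich ferromagnet below a doping of order $\sqrt{t/U}$ [3–5]. Numerical work supports ferromagnetic correlations at large $U/t$ [6, 7]. A trial state, however, bounds the energy from above only and does not determine the correlations of the true ground state.

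Rigorous results mainly concern zero hole density. Néel order at half filling and large $U/t$ was recently obtained in Ref. [8]. Nagaoka's theorem [9] treats a single hole, and its extension to positive density is a long-standing problem [10]. At $U=\infty$ and $t'=0$, the polarized Fermi sea has energy $-4t\delta+2\pi t\delta^2$ per site for small $\delta$. The best lower bound known to us is the hard-core boson energy of Becca *et al.* [11]. It exceeds $-4t\delta$ only by a term of order $t\delta^2/|\ln\delta|$, so it gives zero for the coefficient of $\delta^2$.

Thus the missing ingredient is a lower bound that retains the Fermi statistics of the holes in an arbitrary quantum spin background. We prove such a bound, with the coefficient $2\pi\theta$. To our knowledge, it gives the first proof of local Nagaoka ferromagnetism at positive hole density in this model, and the first rigorous location of the boundary of antiferromagnetic SRO. The results are asymptotic in $t/U$ and $\delta$ (see Sec. 5.3).

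The idea is as follows. A slow hole aligns the spins around it, so the spin direction near a hole can be read off from a few sites. After this measurement the holes behave as spinless fermions. They are confined to the aligned regions and move in a classical gauge field, where known spectral inequalities apply.

Several tools are borrowed. The trial state is that of Refs. [3, 4], and the picture of spinless carriers in a spin background goes back to Ref. [12]. The path estimates follow the comparison method for shuffles and the fifteen puzzle [13]. The measurement is that of the quantum de Finetti theorem [14]. The constant $\theta$ comes from continuum results of Laptev and Weidl [15] and of Frank, Loss and Weidl [16]. Eigenvalue sums were used to prove segregation in the Falicov–Kimball model [17], where the background is classical from the outset.

Section 2 separates the hole and spin energies, and Sec. 3 proves the exclusion principle. The free energy and the susceptibility are bounded in Sec. 4. The results on SRO follow in Sec. 5, and Sec. 6 is a summary.

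## 2 Effective free-energy functional

### 2.1 Model and variational bound

We take transfer integrals $-t<0$ and $-t'\ge0$ between nearest and next-nearest neighbours, with $t'/t$ fixed. This includes the hole-doped case $t'/t=-0.16$ of Ref. [1]. After a sign change of the Fermi operators on one sublattice,

$$
\mathcal H=\sum_{(ij)\sigma}t_{ij}\,(c^\dagger_{i\sigma}c_{j\sigma}+{\rm h.c.})+U\sum_i d_i-2h\sum_iS_i^z ,\tag{2.1}
$$

where $t_{ij}=t$ or $|t'|$, and $h\ge0$. The operators $d_i$ and $e_i$ project onto a doubly occupied and an empty site. The value $U=\infty$ is allowed.

We consider translation-invariant states $\omega$ of the infinite lattice with density $1-\delta$. Their entropy per site is affine and upper semicontinuous [18]. The equilibrium states minimize the free energy per site $\mathcal F(\omega)$, and $f$ denotes the minimum.

Let $\mathcal F_H$ and $f_H$ be the same quantities for the Heisenberg model

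$$
\mathcal H_H=\sum_{(ij)}J_{ij}\,(\mathbf S_i\cdot\mathbf S_j-\tfrac14)-2h\sum_iS_i^z ,
$$

with couplings $J=4t^2/U$ and $J'=4t'^2/U$. We define

$$
E=2\pi(t+2|t'|)\delta^2,\qquad p=-h-f_H,\qquad \Delta f=f-f_H+4(t+|t'|)\delta .\tag{2.2}
$$

Here $p$ is the cost per site of polarizing the spins, and $0\le p\le C(J+T)$. Throughout, $C$ denotes constants whose values are not needed.

The symbol $o(\cdot)$ refers to an arbitrary sequence of parameters with

$$
W/t\to0,\qquad W=t\delta^2+J+T+h .\tag{2.3}
$$

No relation between $\delta$ and $t/U$ is assumed. It suffices to prove each estimate along a subsequence, and we pass to subsequences freely.

As a trial state we mix a polarized Fermi sea of hole density $\delta/y$, with weight $y$, and the undoped equilibrium state. In the polarized sea a hole of momentum $\mathbf k$ has kinetic energy at most $-4(t+|t'|)+(t+2|t'|)k^2$. The undoped free energy is at most $f_H+O(t^3/U^2)$, by (2.5) below and the variational principle. Filling a disc of momenta gives

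$$
\Delta f\le\Phi(E,p)+o(W),\qquad 
\Phi(E,p)=\inf_{0<y\le1}\Big(\frac Ey+py\Big)=\begin{cases}2\sqrt{Ep},&E\le p,\\ E+p,&E\ge p.\end{cases}\tag{2.4}
$$

The optimal density $\delta/y$ tends to zero, so the disc fits into the Brillouin zone.

### 2.2 Separation of hole and spin energies

Let $\omega$ be any state with $\mathcal F(\omega)\le f+o(W)$. We split the hopping term into parts $K_0,K_\pm$ that change the number of doubly occupied sites by $0,\pm1$. With $X=(K_+-K_-)/U$, Taylor's formula gives the standard expansion [19]

$$
e^X\mathcal He^{-X}=U\sum_id_i+K_0+\frac{[K_+,K_-]+[K_+-K_-,K_0]}{U}-2h\sum_iS^z_i+\ldots\tag{2.5}
$$

The remainder consists of unitarily conjugated commutators of finite-range operators. Its norm is at most $Ct^3/U^2$ per site.

Put $\tilde\omega=\omega(e^{-X}\cdot\,e^X)$ and $d=\tilde\omega(d_i)$. We empty every doubly occupied site by the operation with Kraus operators $1-d_i$ and $c_{i\downarrow}c_{i\uparrow}$. This turns $\tilde\omega$ into a state $\omega'$ without double occupancy and with hole density $\delta+2d$. For an operator $A$ on $n$ sites with $\|A\|\le1$,

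$$
|\omega(A)-\tilde\omega(A)|\le Cn\,t/U,\qquad|\tilde\omega(A)-\omega'(A)|\le2nd .\tag{2.6}
$$

The first bound follows from $\|[X,A]\|\le Cnt/U$. The second holds if $A$ conserves the number of doubly occupied sites, because then only configurations containing such a site contribute to the difference. At $U=\infty$ we set $\omega'=\omega$ and omit all terms containing $d$.

On the space without double occupancy we define

$$
k_{ij}=e_i+e_j+\sum_\sigma(c^\dagger_{i\sigma}c_{j\sigma}+{\rm h.c.})\ \ge0 ,\tag{2.7}
$$

with the hopping projected onto that space. Let $\kappa$ be the sum of $\omega'(k_{ij})$ over the two nearest-neighbour bond directions, and $\kappa'$ the sum over the two diagonals. By (2.6), the expectation of $K_0$ per site in $\tilde\omega$ is at least $-4(t+|t'|)\delta+t\kappa+|t'|\kappa'-Ctd$.

Equations (2.4) and (2.5) imply $Ud\le Ct$, so $d\to0$. Hence $\omega$, $\tilde\omega$ and $\omega'$ converge locally to one state $\omega_\infty$ in which all sites are singly occupied. In such a state the first commutator in (2.5) gives the exchange energy. The second has zero expectation, since it changes the double occupancy. Using the semicontinuity of the entropy, we obtain

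$$
t\kappa+|t'|\kappa'+\tfrac12Ud+\big[\mathcal F_H(\omega_\infty)-f_H\big]\le\Delta f+o(W).\tag{2.8}
$$

For a finite set $B$ of sites, let $P_B$ project onto its singly occupied states of maximal total spin. For $r\times r$ blocks, $\omega_\infty(P_B)$ decreases to a limit $y_\infty$ as $r\to\infty$. The spin term in (2.8) obeys

$$
\mathcal F_H(\omega_\infty)-f_H\ge p\,y_\infty .\tag{2.9}
$$

To see this, let $\mathcal H_B$ be the Heisenberg Hamiltonian of an isolated block, $r^2f_r$ its free energy, and $\lambda=-r^2(h+f_r)$. The projector $P_B$ commutes with $\mathcal H_B$ and has rank $r^2+1$, and $\mathcal H_B\ge-hr^2$ on its range. Therefore

$$
{\rm Tr}\,e^{-(\mathcal H_B-\lambda P_B)/T}\le(r^2+2)\,e^{-r^2f_r/T}.
$$

The Gibbs variational principle and the subadditivity of entropy yield

$$
\mathcal F_H(\omega_\infty)\ge f_r-(h+f_r)\,\omega_\infty(P_B)-CJ/r-Tr^{-2}\ln(r^2+2).
$$

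At $T=0$ this follows directly from $\mathcal H_B-\lambda P_B\ge r^2f_r$. Letting $r\to\infty$ proves (2.9).

### 2.3 Spin alignment around a hole

For a finite permutation $g$ of sites, let $\Pi_g$ be ${\rm sgn}(g)$ times the unitary that fixes the vacuum and maps $c_{i\sigma}$ to $c_{g(i)\sigma}$. These operators represent the permutation group.

A transposition $\Pi_{ij}$ equals $-1$ on two empty sites and $\frac12+2\mathbf S_i\cdot\mathbf S_j$ on two singly occupied sites. Moreover, $k_{ij}=1-\Pi_{ij}$ if at least one of the sites is empty, and $k_{ij}=0$ otherwise.

Represent $\omega'$ on a large finite region by a vector $\psi$, using an auxiliary space if the state is mixed. Appendix A shows that, for sites $j\ne l$ within distance $r$ of $i$,

$$
\|e_i(1-\Pi_{jl})\psi\|\le Cr\sqrt\kappa,\qquad\|e_ie_l\psi\|\le Cr\sqrt\kappa\quad(l\ne i).\tag{2.10}
$$

The case $j=i$ is included in the first bound.

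## 3 Exclusion principle for the holes

In this section $\omega'$ is any translation-invariant state without double occupancy, and $\delta$ denotes its hole density. Let $y_{r,\eta}$ be the probability that an $r\times r$ block is singly occupied and has total spin at least $(1-\eta)r^2/2$.

**Proposition.** *Let $\delta\to0$ with $\kappa=O(\delta^2)$. Fix $\eta>0$, and let $r\ge2$ be constant or depend on $\delta$, with $r^2\delta\to0$. Then*

$$
y_{r,\eta}\,\kappa\ge[2\pi\theta-o(1)]\,\delta^2,\qquad y_{r,\eta}\,\kappa'\ge[4\pi\theta-o(1)]\,\delta^2,\qquad\theta=2(3/5)^{3/2}.\tag{3.1}
$$

We prove both bounds together. Let $(u_1,u_2)$ be either the two unit vectors or the two diagonals, so that $u^2=|u_\alpha|^2$ is 1 or 2. We write $\kappa_\alpha=\omega'(k_{0,u_\alpha})$.

### 3.1 Measurement of the local spin directions

Fix $\varepsilon>0$ and put $\ell=\lfloor\varepsilon\delta^{-1/2}\rfloor$ and $m=\lfloor\delta^{-1/8}\rfloor$. Take an $N\times N$ patch of the coarse lattice $\ell(\mathbb Zu_1+\mathbb Zu_2)$. Its points $z$ are called *nodes*. The $\ell-1$ sites between two adjacent nodes form a *link*. The sites in the open square $z+(0,\ell)u_1+(0,\ell)u_2$ form the *cell* of $z$.

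Each cell is divided in the same way into a set $R_z$ of $m$ sites, an $r\times r$ block $B_z$, and the remainder $D_z$. We place $R_z$ within distance $Cm$ of $z$, and $B_z$ within distance $C(m+r)$. Then $|D_z|=|D|=u^2\ell^2[1+o(1)]$. All estimates below are uniform in $N$ and $z$, and the constants $C$ do not depend on $\varepsilon$.

Let $F_z$ be the spectral projector of the nonnegative operator $r^{-4}\sum_{j<l\in B_z}(1-\Pi_{jl})$ for the interval $[0,\eta/4]$. On singly occupied states of total spin $S$ this operator is at least $(1-2S/r^2)/4$. Also, $B_z$ contains a hole with probability at most $r^2\delta$. These two facts give the first bound in

$$
\omega'(F_z)\le y_{r,\eta}+o(1),\qquad\|(1-F_z)e_z\psi\|^2\le C(m+r)^2\delta^2/\eta=o(\delta),\tag{3.2}
$$

and the second follows from (2.10) and Markov's inequality. Every permutation of $R_z$ is a product of fewer than $m$ transpositions, so (2.10) also gives

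$$
\|(1-P_{R_z})e_z\psi\|\le Cm^2\delta=o(\sqrt\delta).\tag{3.3}
$$

For a unit spinor $\zeta$, let $|\zeta^m\rangle$ be the state in which each site of $R_z$ carries one electron with spinor $\zeta$. With the normalized invariant measure,

$$
(m+1)\int d\zeta\,|\zeta^m\rangle\langle\zeta^m|=P_{R_z}.\tag{3.4}
$$

In each cell we perform the measurement with Kraus operators $\sqrt{m+1}\,F_z|\zeta^m\rangle\langle\zeta^m|$ (outcome $\zeta_z=\zeta$) and $1-F_zP_{R_z}$ (outcome $\zeta_z=0$). This maps $\psi$ isometrically to a vector-valued function $\Psi$ of the outcomes. Norms of such functions include the integral over outcomes. The map commutes with all operators on nodes, links and the sets $D_z$.

Let $\Omega$ be the set of nodes with $\zeta_z\neq0$. Its mean size is at most $N^2\omega'(F_z)$.

For an unmeasured site $x$ we define

$$
a^\dagger_{x|z}=\sum_\sigma\zeta_{z\sigma}c^\dagger_{x\sigma}e_x,\qquad q_{x|z}=a^\dagger_{x|z}a_{x|z},\qquad\phi_z=a^\dagger_{z|z}\Psi .\tag{3.5}
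$$

Thus $a^\dagger_{x|z}$ fills a hole at $x$ with the spin measured near $z$, and $q_{x|z}$ projects onto that spin. The vector $\phi_z$ serves as the hole wave function. It vanishes for $z\notin\Omega$, and by (3.2) and (3.3)

$$
\delta-o(\delta)\le\|\phi_z\|^2\le\delta .\tag{3.6}
$$

For $x\ne z$, Eq. (3.4) with $m+1$ sites gives

$$
\|q_{x|z}e_z\Psi\|^2=\frac{m+1}{m+2}\,\|F_zP_{R_z\cup x}\,e_z\psi\|^2 .
$$

Furthermore,

$$
P_{R_z\cup x}=\frac1{m+1}\Big(1+\sum_{j\in R_z}\Pi_{xj}\Big)P_{R_z}(1-e_x).
$$

The three factors are contractions. By (2.10) and (3.3), each changes $e_z\psi$ by at most $C|x-z|\delta+o(\sqrt\delta)$ in norm. Together with (3.2), this shows that

$$
\|(1-q_{x|z})e_z\Psi\|\le C|x-z|\,\delta+o(\sqrt\delta).\tag{3.7}
$$

### 3.2 Transformation to a gauge-field problem

Consider adjacent nodes $z$ and $z'=z+\ell u_\alpha$, and write $x_j=z+ju_\alpha$. The unitary $\Pi'_{ij}=\Pi_{ij}(1-2e_ie_j)$ satisfies

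$$
\|\Pi'_{ij}e_j\psi-e_i\psi\|^2\le\omega'(k_{ij}).
$$

Indeed, only states with one electron on the bond contribute, and on them $(1-\Pi_{ij})e_i(1-\Pi_{ij})=k_{ij}$.

The product $G=\Pi'_{x_0x_1}\cdots\Pi'_{x_{\ell-1}x_\ell}$ moves a hole from $z'$ to $z$. The triangle inequality gives $\|Ge_{z'}\psi-e_z\psi\|\le\ell\sqrt{\kappa_\alpha}$, that is,

$$
{\rm Re}\,\langle e_z\psi,Ge_{z'}\psi\rangle\ge\delta-\tfrac12\ell^2\kappa_\alpha .\tag{3.8}
$$

For an outcome with $z,z'\in\Omega$, the projector $q=q_{z|z}q_{z'|z'}$ has rank one on the two nodes. Hence

$$
q\,a^\dagger_{z|z}Ga_{z'|z'}\,q=q\,M
$$

defines a contraction $M$ that is even in the Fermi operators and acts on the link only. For other outcomes we put $M=0$. Since $G$ shifts the contents of $x_j$ to $x_{j+1}$ for $j<\ell$,

$$
\begin{aligned}
\langle\phi_z,M\phi_{z'}\rangle&=\langle e_z\Psi,\;q_{z'|z'}\,G\,q_{z|z}\,e_{z'}\Psi\rangle\\
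&=\langle q_{x_1|z}\,e_z\Psi,\;G\,q_{x_{\ell-1}|z'}\,e_{z'}\Psi\rangle\\
&=\langle e_z\psi,Ge_{z'}\psi\rangle+o(\delta).
\end{aligned}\tag{3.9}
$$

In the second line each projector acts next to a hole, so (3.7) justifies the last step.

We choose a Jordan–Wigner ordering in which the nodes and the sets $D_z$ come first, followed by the links one after another. Each $M$ then acts on its own tensor factor. The Fermi operators on nodes and on the $D_z$ act trivially on all these factors. We double each link factor, place $\Psi$ in the first copy, and introduce the unitary dilation

$$
V=\begin{pmatrix}M&\sqrt{1-MM^\dagger}\\ \sqrt{1-M^\dagger M}&-M^\dagger\end{pmatrix}.
$$

Then $\langle\phi_z,V\phi_{z'}\rangle=\langle\phi_z,M\phi_{z'}\rangle$, and (3.6), (3.8) and (3.9) give

$$
\|\phi_z-V\phi_{z'}\|^2\le\ell^2\kappa_\alpha+o(\delta).
$$

The unitaries $V$ of different links commute with each other and with all $a^\dagger_{x|z}$ for $x\in\{z\}\cup D_z$. We may therefore decompose $\Psi$ into their joint eigenspaces. Let $\xi$ label the measurement outcome together with the eigenvalues.

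For fixed $\xi$ the $V$ are phases, which form a classical gauge field. Let $L$ be the magnetic Laplacian with quadratic form $\sum_{\rm links}|\phi_z-V\phi_{z'}|^2$ on functions vanishing outside $\Omega$. Links leaving the patch contribute at most $4N\delta$. Summing over the patch and over $\xi$, we get

$$
\langle\phi,L\phi\rangle\le N^2\big[\ell^2(\kappa_1+\kappa_2)+o(\delta)\big]+4N\delta .\tag{3.10}
$$

### 3.3 Pauli bound and kinetic energy

We compare $\phi_z$ with the cell average $\bar\phi_z=|D|^{-1}\sum_{x\in D_z}a^\dagger_{x|z}\Psi$. From $a^\dagger_{x|z}\Pi_{xz}=\Pi_{xz}a^\dagger_{z|z}$ we have

$$
a^\dagger_{x|z}\Psi-\phi_z=a^\dagger_{x|z}(1-\Pi_{xz})\Psi+(\Pi_{xz}-1)\,a^\dagger_{z|z}(1-q_{x|z})\Psi .
$$

The factor $1-q_{x|z}$ could be inserted because $\Pi_{xz}=1$ on two equal spinors. Equations (2.10) and (3.7) bound the two terms, so that

$$
\|\phi_z-\bar\phi_z\|\le[C\varepsilon+o(1)]\sqrt\delta .\tag{3.11}
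$$

The sets $D_z$ are disjoint. For any numbers $w_z$, the vector $\sum_zw_z\bar\phi_z(\xi)$ therefore arises from $\Psi(\xi)$ by creating one electron in an orbital of squared norm at most $\sum_z|w_z|^2/|D|$, and then projecting out double occupancy on the $D_z$. The anticommutation relations imply

$$
\Big\|\sum_zw_z\bar\phi_z(\xi)\Big\|^2\le\frac{\|\Psi(\xi)\|^2}{|D|}\sum_z|w_z|^2 .\tag{3.12}
$$

This is the Pauli principle for a single species of holes.

Appendix B shows that, for every $\Omega$, every gauge field and small $\mu>0$,

$$
{\rm Tr}\,(\mu-L)_+\le(1+C\sqrt\mu)\,\frac{\mu^2|\Omega|}{8\pi\theta},\tag{3.13}
$$

where $(\cdot)_+$ denotes the positive part. Applying (3.12) to each eigenvector of $L$ and summing over $\xi$ yields

$$
\|(\mu-L)_+^{1/2}\bar\phi\|^2\le(1+C\sqrt\mu)\,\frac{\mu^2N^2\omega'(F_z)}{8\pi\theta|D|}.\tag{3.14}
$$

On the other hand, $L\ge\mu-(\mu-L)_+$ and $L\ge0$ give

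$$
\langle\phi,L\phi\rangle\ge\mu\|\phi\|^2-\Big(\|(\mu-L)_+^{1/2}\bar\phi\|+\sqrt\mu\,\|\phi-\bar\phi\|\Big)^2 .
$$

We insert (3.2), (3.6), (3.10), (3.11) and (3.14), put $\mu=\nu\varepsilon^2$, and divide by $N^2\varepsilon^2\delta$. Let $N\to\infty$, and then $\delta\to0$ along a subsequence on which $y_{r,\eta}\to y$. The result is

$$
\liminf\frac{\kappa_1+\kappa_2}{\delta^2}\ge\nu-\left(\nu\sqrt{\frac{(1+C\varepsilon\sqrt\nu)\,y}{8\pi\theta u^2}}+C\varepsilon\sqrt\nu\right)^2 .
$$

As $\varepsilon\to0$ the right side tends to $\nu-\nu^2y/(8\pi\theta u^2)$, for every $\nu>0$. The left side is finite in the nearest-neighbour case, so $y>0$. The choice $\nu=4\pi\theta u^2/y$ proves (3.1). ∎

## 4 Free energy and spin susceptibility

We return to the states of Sec. 2.2. If $t\delta^2=o(W)$, then $\Phi(E,p)=o(W)$, and (2.8) gives $\Delta f\ge-o(W)$.

Otherwise we may assume $W=O(t\delta^2)$. Then (2.4) and (2.8) imply that $\kappa$ and $d$ are $O(\delta^2)$. The hole density of $\omega'$ is $\delta[1+o(1)]$, and the Proposition applies. For fixed $r$ and $\eta<2/r^2$ we have $y_{r,\eta}\to\omega_\infty(P_B)$. Letting $r\to\infty$ afterwards, we find

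$$
\liminf\frac{t\kappa+|t'|\kappa'}{E}\ge\frac\theta{y_\infty}.\tag{4.1}
$$

Equations (2.8), (2.9) and (4.1) give $\Delta f\ge\theta E/y_\infty+py_\infty-o(W)$. With (2.4), this proves the following result.

**Theorem 1.** *As $W/t\to0$,*

$$
\Phi(\theta E,p)-o(W)\;\le\;f-f_H+4(t+|t'|)\delta\;\le\;\Phi(E,p)+o(W).\tag{4.2}
$$

The two values of $\Phi$ differ by less than 3.6% for $E\le p$, and by less than 7.1% in general.

At $T=0$ we define the finite-field susceptibility by

$$
\chi(\delta,h)=\frac2{h^2}\,[f(\delta,0)-f(\delta,h)] .
$$

It equals the uniform static susceptibility whenever the response is linear up to $h$. Let $\chi_H(h)$ be its value in the Heisenberg model.

The function $p(h)$ is convex. It vanishes at $h_s=2(J+J')$, because $\frac14-\mathbf S_i\cdot\mathbf S_j\le n_{i\downarrow}+n_{j\downarrow}$. A canted Néel state gives $f_H\le-J-h^2/4J$ for $h\le2J$. In this range, therefore,

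$$
J(1-h/2J)^2\le p(h)\le p(0)\,(1-h/h_s).
$$

Applying (4.2) at the fields $0$ and $h$, we obtain a two-sided bound.

**Theorem 2.** *Let $T=0$, let $h/J\in(0,2)$ be fixed, and let $E\le J(1-h/2J)^2$. As $U/t\to\infty$, up to errors $o(1/J)$,*

$$
\frac{4\sqrt{Ep(0)}}{h^2}\Big(\sqrt\theta-\sqrt{1-h/h_s}\Big)\le\chi(\delta,h)-\chi_H(h)\le\frac{4\sqrt{Ep(0)}}{h^2}.\tag{4.3}
$$

Both bounds are proportional to $\delta$, and the lower one is positive for $h\ge0.071\,h_s$. For such fields doping raises the susceptibility by a relative amount of order $\delta\sqrt{U/t}$. This is a rigorous counterpart of the increase found at the saddle point in Ref. [1].

## 5 Results on short-range order and discussion

We now set $T=h=0$. The states considered are still all those with energy at most $f+o(W)$. They include the equilibrium states at temperatures $o(t\delta^2+J)$, since the entropy per site is at most $\ln4$.

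### 5.1 Antiferromagnetic versus ferromagnetic short-range order

Let $\Gamma_1$ and $\Gamma_2$ be the averages of $\omega(\mathbf S_i\cdot\mathbf S_j)$ over nearest and next-nearest neighbours, and put

$$
\Gamma=(1-w)\Gamma_1+w\Gamma_2,\qquad w=\frac{t'^2}{t^2+t'^2}.
$$

We write $\frac14-b$ for the value of $\Gamma$ in the Heisenberg ground state, so that $p=2b(J+J')$. The Néel state and Anderson's bound $\Gamma_{1,2}\ge-\frac38$ [20] give $(1-w)/2\le b\le\frac58$. The relevant scaling variable is

$$
s=\lim\sqrt{E/p}=\lim\;\delta\,\sqrt{\frac{\pi U(t+2|t'|)}{4b\,(t^2+t'^2)}}\ \in[0,\infty].
$$

Define $Y\in[0,1]$ by $\lim\Gamma=\frac14-b(1-Y)$. The spin term in (2.8) then equals $pY$. Equation (2.9), applied with any positive overall exchange scale, gives $Y\ge y_\infty$.

For $s=0$, Eqs. (2.4) and (2.8) force $Y=0$. For $s>0$ they combine with (4.1) to give

$$
\frac\theta Y+\frac Y{s^2}\le\Phi(1,s^{-2}).\tag{5.1}
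$$

It remains to solve this quadratic inequality.

**Theorem 3.** *Every limit of $\Gamma$ has the form $\frac14-b(1-Y)$ with $y_-(s)\le Y\le y_+(s)$, where*

$$
y_+=\min\{1,(1+\sqrt{1-\theta})\,s\},\qquad
y_-=\begin{cases}(1-\sqrt{1-\theta})\,s,&s\le1,\\[2pt] \frac12\Big[1+s^2-\sqrt{(1+s^2)^2-4\theta s^2}\Big],&s\ge1.\end{cases}\tag{5.2}
$$

*The function $y_-$ increases to $y_-(\infty)=\theta$.*

Since $\sqrt{1-\theta}=0.2654\ldots$, the antiferromagnetic correlation initially weakens in proportion to $\delta\sqrt{U/t}$. It keeps its Heisenberg value if and only if $\delta\sqrt{U/t}\to0$.

The limit of $\Gamma_1$ is negative if $\lim\Gamma<-3w/8$ and positive if $\lim\Gamma>w/4$. Inserting (5.2) with the least favourable value of $b$, we obtain

$$
\Gamma_1<0\ \text{ for }\ \delta\le c_-\sqrt{t/U},\qquad\Gamma_1>0\ \text{ for }\ \delta\ge c_+\sqrt{t/U},\tag{5.3}
$$

with the following constants, rounded outwards.

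| $t'/t$ | Input for $b$ | $c_-$ | $c_+$ |
|---|---|---|---|
| $0$ | rigorous bounds | 0.31 | 0.73 |
| $-0.16$ | rigorous bounds | 0.25 | 0.66 |
| $0$ | Monte Carlo value $0.5847$ [21] | 0.39 | 0.68 |

More precisely, there are positive $U_0,\delta_0,\tau_0$ such that (5.3) holds in every equilibrium state with $U_0\le U<\infty$, $\delta\le\delta_0$ and $T\le\tau_0(t\delta^2+J)$. Otherwise a sequence of counterexamples would contradict Theorem 3.

At $T>0$ magnetic long-range order is absent in two dimensions [22]. In that case (5.3) establishes a paraphase with antiferromagnetic SRO in the exact model. At strong coupling it gives way to ferromagnetic SRO, whereas the saddle point of Ref. [1] at moderate coupling leads to a Pauli paraphase.

### 5.2 Ferromagnetic domains

Let $s>0$. Equality holds in (5.1) at $Y=y_-$, so (2.4), (2.8) and $Y\ge y_-$ imply

$$
t\kappa+|t'|\kappa'\le[\theta/y_-+o(1)]\,E .
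$$

We compare this with (3.1), now allowing $r$ to grow. In addition, (2.10) gives $\omega'(e_i(1-\Pi_{jl}))=o(\delta)$ and $\omega'(e_ie_l)=o(\delta)$ at distances $o(\delta^{-1/2})$. Since $t/U$ and $d$ are $O(\delta^2)$, Eq. (2.6) carries these estimates over from $\omega'$ to $\omega$.

**Theorem 4.** *Let $s>0$, $\eta>0$ and $r^2\delta\to0$. In the state $\omega$, and for distinct sites $i,j,l$ at mutual distances at most $r$,*

$$
\liminf y_{r,\eta}\ge y_-(s),\qquad\frac{\omega(e_i\,\mathbf S_j\cdot\mathbf S_l)}{\omega(e_i)}\to\frac14 .\tag{5.4}
$$

Thus almost every hole sits in a ferromagnetic region, even where the average correlation is antiferromagnetic.

At $U=\infty$ and $t'=0$, Theorems 1, 3 and 4 give, as $\delta\to0$,

$$
\theta-o(1)\le\frac{f+4t\delta}{2\pi t\delta^2}\le1+o(1),\qquad\liminf y_{r,\eta}\ge\theta,\qquad\liminf\Gamma_1>0.205 .\tag{5.5}
$$

The first inequality removes the logarithm from the bound of Ref. [11] and comes within 7.1% of the Nagaoka coefficient. The other two are a local form of Nagaoka's theorem in which the volume tends to infinity at fixed hole density.

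### 5.3 Range of validity

The constants $U_0$, $\delta_0$ and $\tau_0$ have not been evaluated, so no statement is made about $U/t\simeq8$. Particle–hole symmetry extends the results to electron doping with $t'\ge0$, but not with $t'<0$. Theorem 2 does not reach the limit $h/J\to0$. Theorem 4 concerns scales below $\delta^{-1/2}$, and implies neither ferromagnetic long-range order nor macroscopic phase separation.

The factor $\theta$ enters only through (3.13). If that inequality held with $\theta=1$, the bounds in (4.2) would coincide, as would those in (5.2). The corresponding continuum inequality for arbitrary magnetic fields is, to our knowledge, still open [23].

## 6 Summary

The SRO of the doped Hubbard model has been analysed at strong coupling by means of three ingredients.

(i) The kinetic energy of a hole controls the alignment of the spins around it.

(ii) A measurement of local spin directions reduces the holes to spinless fermions in a classical gauge field.

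(iii) A magnetic eigenvalue inequality bounds their energy in terms of the ferromagnetic area.

For large $U/t$ and small $\delta$ they lead to these conclusions.

(i) Antiferromagnetic SRO turns into ferromagnetic SRO between $0.31\sqrt{t/U}$ and $0.73\sqrt{t/U}$ for $t'=0$, with similar bounds for $t'/t=-0.16$.

(ii) The doping dependence of the free energy beyond the band-edge term is fixed to within 7.1%, up to errors $o(W)$.

(iii) At $U=\infty$ more than 92% of the lattice is locally ferromagnetic.

(iv) The finite-field spin susceptibility increases upon doping.

## Appendix A: Moving a hole

Put $\Delta_i(g)=\|(\Pi_ge_i-e_{g(i)})\psi\|=\|e_i(1-\Pi_g^{-1})\psi\|$. Then

$$
\Delta_i(g'g)\le\Delta_i(g)+\Delta_{g(i)}(g').\tag{A.1}
$$

Thus the costs of successive moves of a marked hole add up.

*One plaquette.* Let $v$ be annihilated by the four operators $k_{ij}$ on the edges of a plaquette. On each edge, $\Pi_{ij}e_iv=e_jv$ and $e_ie_jv=0$. Carrying the hole once around shows that $e_iv$ is invariant under the cyclic permutation of the other three sites. Hence all three are occupied.

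A cyclically invariant state of three spins $\frac12$ is totally symmetric. It follows that $(\Pi_ge_i-e_{g(i)})v=0$ for every permutation $g$ of the plaquette. The plaquette space is finite-dimensional, so $\sum k_{ij}$ has a gap above its kernel. Consequently,

$$
\Delta_i(g)\le C\sqrt\kappa .\tag{A.2}
$$

*Two plaquettes.* In a $2\times3$ rectangle, first move the hole to the common edge. The permutations within the two plaquettes that fix the hole generate all permutations of the other five sites. By (A.1), the bound (A.2) therefore holds for all permutations of the rectangle. In particular, it holds for any permutation of three consecutive sites of a lattice path, one of which carries the hole.

*Long distances.* Take a shortest path of $n$ steps from $i$ to $l$. Denote the marked hole by $\circ$ and the other contents, which may include holes, by $1,\ldots,n$. We perform

$$
(\circ,1,\ldots,n)\to(1,\ldots,n-1,\circ,n)\to(\circ,n,1,\ldots,n-1)\to(n,1,\ldots,n-1,\circ).
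$$

The first and last stages consist of single hops. The middle stage consists of the three-site moves $(j,\circ,n)\to(\circ,n,j)$. The net effect is the transposition of $i$ and $l$, reached in fewer than $3n$ moves. Hence $\|e_i(1-\Pi_{il})\psi\|\le Cn\sqrt\kappa$.

The transposition of two other sites $j,l$ results from the three jumps $i\to j\to l\to i$. Finally, $2e_ie_l=e_le_i(1-\Pi_{il})$. This proves (2.10).

## Appendix B: Eigenvalue sums in a gauge field

We use the theorem of Laptev and Weidl [15]: for a nonnegative, square-integrable, matrix-valued function $Q$ on the line, the negative eigenvalues $\epsilon_j$ of $-d^2/dx^2-Q$ satisfy

$$
\sum_j|\epsilon_j|^{3/2}\le\frac3{16}\int{\rm tr}\,Q(x)^2\,dx .\tag{B.1}
$$

The following argument adapts Refs. [15, 16] to the lattice.

Identify the coarse lattice with $\mathbb Z^2$ and gauge away the horizontal phases. For a function $\varphi$ supported in $\Omega$, let $\varphi_n$ be its restriction to column $n$, and put $\mathcal K=\sum_n\|\varphi_{n+1}-\varphi_n\|^2$. Let $L_n$ be the vertical part of $L$ on the column $\Omega_n$ of $\Omega$. For $0<\lambda\le\frac14$ put $Q_n=(\lambda-L_n)_+$, extended by zero. Then $0\le Q_n\le\lambda$ and

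$$
\langle\varphi,(L-\lambda)\varphi\rangle\ge\mathcal K-\sum_n\langle\varphi_n,Q_n\varphi_n\rangle .
$$

Let $v(x)$ be the linear interpolation of the $\varphi_n$, and set $Q(x)=Q_n$ for $|x-n|<\frac12$. Then $\int\|v'\|^2=\mathcal K$ and $\int\|v\|^2\le\|\varphi\|^2$. The squared $L^2$ distance between $v$ and the step function with values $\varphi_n$ is $\mathcal K/12$. With $\alpha=\sqrt\lambda$, the Cauchy–Schwarz inequality gives

$$
\sum_n\langle\varphi_n,Q_n\varphi_n\rangle\le(1+\alpha)\int\langle v,Qv\rangle+(1+\alpha^{-1})\frac{\lambda\mathcal K}{12}.
$$

The last term is at most $\alpha\mathcal K$, so

$$
\langle\varphi,(L-\lambda)\varphi\rangle\ge(1-\alpha)\int\|v'\|^2-(1+\alpha)\int\langle v,Qv\rangle .
$$

The map $\varphi\mapsto v$ is injective and does not increase the norm. By the min–max principle, each negative eigenvalue of $L-\lambda$ is therefore at least the corresponding eigenvalue of the form on the right. Equation (B.1) yields

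$$
{\rm Tr}\,(\lambda-L)_+^{3/2}\le\tfrac3{16}(1+C\sqrt\lambda)\sum_n{\rm tr}\,Q_n^2 .\tag{B.2}
$$

Within one column the vertical phases can also be gauged away. Then $L_n$ is a compression of the free chain Laplacian, and Jensen's inequality gives

$$
{\rm tr}\,Q_n^2\le|\Omega_n|\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,(\lambda-2+2\cos k)_+^2\le\frac{8}{15\pi}(1+C\lambda)\,\lambda^{5/2}|\Omega_n| .
$$

Thus ${\rm Tr}\,(\lambda-L)_+^{3/2}\le(1+C\sqrt\lambda)\,\lambda^{5/2}|\Omega|/(10\pi)$. Finally, for all real $\epsilon$,

$$
(\mu-\epsilon)_+\le\frac4{3^{3/2}\sqrt\mu}\,\Big(\frac{5\mu}4-\epsilon\Big)_+^{3/2},
$$

because the right side is convex and touches the line $\mu-\epsilon$ at $\epsilon=\mu/2$. Choosing $\lambda=5\mu/4$ gives the coefficient $(5/3)^{3/2}/(16\pi)=1/(8\pi\theta)$, which proves (3.13).
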